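\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[Incompressibility of enumerative problems]{Incompressibility of flexes, Weierstrass points and lines on the quintic threefold}
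\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the essential dimension of three classical enumerative problems. It is $d(d+3)/2-8$ for the flexes of a plane curve of degree $d\geq4$, it is $3g-3$ for the Weierstrass points of a curve of genus $g\geq3$, and it is $101$ for the $2875$ lines on a quintic threefold. In each case this is the number of moduli. The proof degenerates the problem in several stages, and uses the monodromy that survives each stage to add up ramification at different primes.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Main results}

The solutions of an enumerative problem form a generically finite cover $Y\to X$ of the space of its data. The \textit{essential dimension} of the problem is the least dimension of a variety $X_0$ such that $Y\to X$ is birationally the pullback of a cover of $X_0$ along a dominant rational map $X\dashrightarrow X_0$. In classical terms, it is the least number of parameters to which a rational substitution can reduce the equation of the problem. The notion goes back to Kronecker and Klein and was formalized by Buhler--Reichstein \cite{BR97}. When the general datum has no automorphisms, the number of moduli is an upper bound, and the problem is called \textit{incompressible} if this bound is attained.

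The Galois groups of the classical problems were computed by Harris \cite{Har79} and Eisenbud--Harris \cite{EH87}. Farb--Wolfson \cite{FW19} proposed to study the number of parameters that such problems require. Incompressibility is known for many covers defined by level structures, by work of Farb--Kisin--Wolfson \cite{FKW21} and Brosnan--Fakhruddin \cite{BF24} (see \cite{Che26} for mixed Shimura varieties). This includes the $28$ bitangents of a plane quartic, which amount to a level $2$ structure. Flexes, Weierstrass points and lines on the quintic threefold are not of this kind, because their covers are ramified at smooth members of the family. To our knowledge their essential dimensions have not been determined. We show that all three are incompressible.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thm:intro}
Over $\C$, the essential dimension of
\begin{enumerate}
\item the flexes of a plane curve of degree $d\geq4$ is $d(d+3)/2-8$,
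\item the Weierstrass points of a curve of genus $g\geq3$ is $3g-3$,
\item the lines on a quintic threefold is $101$.
\end{enumerate}
\end{mainthm}

Essential dimension depends only on the Galois closure, so finding one solution takes as many parameters as finding all of them. We do not treat lines on hypersurfaces of degree $2n-3$ in $\PP^n$ for $n\geq5$. We also do not compute the essential dimension at a prime or the resolvent degree, which allow accessory irrationalities.

\subsection{Residual monodromy}

The standard lower bound is the fixed point method of Reichstein--Youssin \cite{RY00} (see also \cite{BF24}): an inertia group containing $(\Z/p)^r$ forces the essential dimension to be at least $r$. It sees one prime at a time. The degenerations that we use mix several primes. For instance, a node permutes flexes in cycles of length three and a hyperflex permutes them by a transposition, and the group $\Z/3\times\Z/2$ accounts for only one parameter. The following inequality allows us to add such contributions.

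\begin{mainprop}[Proposition \ref{prop:val}]
Let $L/F$ be a finite Galois extension of valued fields over $\C$ whose inertia group contains $(\Z/p)^r$. If $k'/k$ is a Galois subextension of the residue extension and $\Gal(k'/k)$ has trivial center, then
\[
\ed(L/F)\geq r+\ed(k'/k).
\]
\end{mainprop}

Restricting a valuation to a field of definition, and arguing by induction on its residue field, is a known technique (see \cite{CS06} and \cite{Mer10}). The main work is to find degenerations in which no parameter is lost.

For flexes, we add to a curve a line passing very close to two of its flexes. These two flexes stay rational and can be used again, which gives an induction on the degree. For Weierstrass points, we degenerate to a cycle formed by one curve of genus two and $g-3$ elliptic curves. The limits of the Weierstrass points are located by slopes of differentials, as in the theory of limit canonical series \cite{EM02} and its tropical versions \cite{AB15}, \cite{AGR23}. For the quintic, we pass to the divisor of quintics with a double line and then approach the Fermat quintic, whose lines were studied by Albano--Katz \cite{AK91}.

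\subsection*{The structure of the paper}

Section \ref{sec:val} contains the inequality above. Sections \ref{sec:flex}, \ref{sec:W} and \ref{sec:quintic} construct the degenerations for flexes, Weierstrass points and lines, and are independent of each other. Section \ref{sec:summary} assembles the proof of Theorem \ref{thm:intro}.

\subsection*{Notation}

All fields contain $\C$, and transcendence degrees are taken over $\C$. Valuations are trivial on $\C$ and written additively. The value group of $F$ is $\Gamma_F$ and its valuation ring is $\cO_F$. An $F$-point of an irreducible complex variety is \textit{generic} if it lies over the generic point.

A \textit{monomial field} over $k$ with parameters $t_1,\dots,t_r$ is the completion $F$ of $k(t_1,\dots,t_r)$ for a valuation $v$, trivial on $k$, such that the $v(t_i)$ are positive real numbers linearly independent over $\Q$. It contains $k[[t_1,\dots,t_r]]$, its residue field is $k$, and the $v(t_i)$ form a basis of $\Gamma_F$.

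We use Newton polygons in the following form. Let $\sum c_nx^n$ be analytic on an annulus over $F$, and let $n_1\leq n_2$ be the extreme indices that minimize $v(c_n)+n\rho$. Then there are $n_2-n_1$ zeros with $v(x)=\rho$. If there is exactly one, it lies in $F$.

\section{Essential dimension and valuations}\label{sec:val}

In this section, we fix the definition of essential dimension and prove the inequality on which all our lower bounds rest.

\begin{defi}
For a finite Galois extension $L/F$, let $\ed(L/F)$ be the least transcendence degree of a subfield $F_0\subset F$ such that $L\subset FL_0$ for some finite Galois extension $L_0/F_0$. For a finite $F$-scheme $Z$, let $\ed(Z/F)=\ed(L/F)$, where $L$ is the splitting field of $Z$, that is, the field of definition of all its geometric points.
\end{defi}

One may take $F_0$ algebraically closed in $F$. Then $\Gal(FL_0/F)=\Gal(L_0/F_0)$, so every \'etale algebra split by $L$ descends to $F_0$. Hence this agrees with the definition in \cite{BR97}. The essential dimension does not increase when $L$ is replaced by a Galois subextension or when the base field is extended.

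\begin{prop}\label{prop:val}
Let $L/F$ be a finite Galois extension, and fix a valuation on $L$ of any rank. Let $l/k$ be the residue extension, and let $k'/k$ be a Galois subextension with group $H$. If $\Gamma_L/\Gamma_F$ contains $(\Z/p)^r$ for a prime $p$, then
\[
\ed(L/F)\geq r+\ed(k'^{Z(H)}/k),
\]
where $Z(H)$ is the center of $H$.
\end{prop}

\begin{proof}
Let $L\subset M=FL_0$ with $\trdeg F_0=\ed(L/F)$. Extend the valuation to $M$ and restrict it to $L_0$. Let $I\subset D$ and $I_0\subset D_0$ be the inertia and decomposition groups of $M/F$ and $L_0/F_0$. Restriction embeds $D$ in $D_0$ and $I$ in $I_0$. As the residue characteristic is zero, ramification theory \cite[Chapter 5]{EP05} gives isomorphisms
\[
I\cong\Hom(\Gamma_M/\Gamma_F,\C^\times),\qquad I_0\cong\Hom(\Gamma_{L_0}/\Gamma_{F_0},\C^\times),
\]
under which $\sigma$ sends $v(a)$ to the residue of $\sigma(a)/a$. Since $D_0$ acts trivially on $\Gamma_{L_0}$ and on $\C$, the group $I_0$ is central in $D_0$.

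By assumption $I$ contains $(\Z/p)^r$, and so does $\Gamma_{L_0}/\Gamma_{F_0}$. The $p$-torsion of the latter group embeds in $\Gamma_{F_0}/p\Gamma_{F_0}$, so $\Gamma_{F_0}$ has rational rank at least $r$. Let $l_0/k_0$ be the residue extension of $L_0/F_0$. Abhyankar's inequality gives $\trdeg k_0\leq\trdeg F_0-r$.

The group $D$ surjects onto the Galois group of the residue extension of $M/F$. The subgroup fixing $l_0$ is $D\cap I_0$, which is central in $D$ and therefore maps into $Z(H)$. Hence $k'^{Z(H)}\subset kl_0$, and $\ed(k'^{Z(H)}/k)\leq\trdeg k_0$.
\end{proof}

\section{Flexes of plane curves}\label{sec:flex}

In this section, we prove the lower bound for flexes by induction on the degree. The induction requires a stronger statement, in which two flexes are rational.

\subsection{Curves with two marked flexes}

Let $d\geq4$ and $N=3d(d-2)$. Let $K_d^0$ be the function field of the projective space of plane curves of degree $d$, and let $\Phi_d$ be the scheme of flexes of the generic curve. By \cite{Har79}, it is \'etale of degree $N$ with Galois group $S_N$. Choose two flexes $A$ and $B$, and let $K_d$ be generated over $K_d^0$ by all points in which the line $AB$ meets the curve. Up to isomorphism, $K_d$ does not depend on the choice.

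\begin{lem}\label{lem:marked}
The line $AB$ meets the curve transversally and contains no third flex. The Galois group of $\Phi_d$ over $K_d$ has trivial center.
\end{lem}

\begin{proof}
The curve $xy(x^{d-2}+y^{d-2})+z^3(x^{d-3}+y^{d-3})=0$ has simple flexes at the smooth points $(1:0:0)$ and $(0:1:0)$, and it is transversal to $z=0$. These properties persist under deformation, so transversality follows from double transitivity. If $AB$ contained a third flex, then by triple transitivity it would contain all $N>d$ flexes. Finally, the Galois group over $K_d$ is a normal subgroup of $S_{N-2}$ of index at most $(d-2)!$, so it contains $A_{N-2}$.
\end{proof}

\subsection{Flexes near a node}

We obtain generic curves by smoothing nodes.

\begin{lem}\label{lem:generic}
Let $f_0=0$ be a generic member of an irreducible family of codimension $n$ of plane curves with $n$ nodes $P_1,\dots,P_n$. Let $G_1,\dots,G_n$ be forms of the same degree, with $G_i(P_j)=0$ exactly when $i\neq j$. Then $f_0+\sum t_iG_i=0$ is a generic plane curve for independent variables $t_i$.
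\end{lem}

\begin{proof}
Tangent vectors to the family are forms vanishing at the nodes, so the $G_i$ span its normal space.
\end{proof}

Let $F$ be a monomial field and let $f=f_0+G\in\cO_F[x,y]$, where all coefficients of $G$ have valuation at least $1$. Suppose that $f_0$ has a singular $\cO_F$-point whose reduction is a node. After an unramified extension that separates the branches, and an affine change of coordinates, we have
\[
f_0=U\cdot(y-\varphi(x))(x-\psi(y))
\]
with $U\in\cO_F[[x,y]]^\times$, $\varphi\in x^2\cO_F[[x]]$ and $\psi\in y^2\cO_F[[y]]$. Unramified extensions do not change value groups, so they are harmless when we compute these.

Define $\gamma\in\cO_F[[x]]$ by $\gamma(x)/x=(G/\partial_yf_0)(x,\varphi(x))$. Its coefficients have valuation at least $1$, and $\gamma(0)$ is a unit times $G(0,0)$. Newton's method, started at $y=\varphi(x)$, converges on the annulus $0<v(x)<1/2$. It shows that $f=0$ contains the graph of an analytic function $y=\varphi-\gamma/x+E$ with $v(E)\geq2-3v(x)$. The flexes on this graph are the zeros of
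\begin{equation}\label{eq:branch}
y''=\varphi''-(\gamma/x)''+E'',\qquad v(E'')\geq2-5v(x).
\end{equation}
We call $\varphi''(0)$ the \textit{curvature} of the branch $y=\varphi(x)$.

\begin{lem}\label{lem:node}
Put $t=G(0,0)$ and $\kappa=\varphi''(0)$. Suppose $v(t)<1.01$ and $v(\kappa)<0.01$.
\begin{enumerate}
\item The curve $f=0$ has a flex with $3v(x)=v(t)-v(\kappa)$.
\item If the branches are $F$-rational, $v(\kappa)>0$ and $\varphi'''(0)$ is a unit, then it has an $F$-rational flex with $v(x)=v(\kappa)$ and $v(y)\geq2v(\kappa)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $0<v(x)<0.35$, formula \eqref{eq:branch} gives $y''=\varphi''(x)-2\gamma(0)x^{-3}$ up to terms of valuation at least $1/4$. On the circle in (1), the dominant terms are those of degree $-3$ and $0$. On the circle in (2), they are those of degree $0$ and $1$.
\end{proof}

\subsection{Quartics}

Consider the rational quartic
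\begin{equation}\label{eq:quartic}
w\longmapsto(X:Y:Z)=(w^3+w^2:w^4+bw^2+c:w+\varepsilon w^2).
\end{equation}
The points $w=0$ and $w=\infty$ both map to $P_1=(0:1:0)$, where the two branches are tangent to $X=0$ and $Z=0$ respectively. If $\varepsilon$ is small and $c$ is a unit, the curvature at $w=0$ is a unit. The branch at $w=\infty$ has curvature $2\varepsilon$, and its third derivative is a unit.

Suppose $\varepsilon=0$ and $b,c$ are independent variables. In the chart $Z=1$ the curve is $(w^2+w,\ w^3+bw+c/w)$. Two points $w\neq w'$ have the same image if and only if $w+w'=-1$ and $\pi=ww'$ satisfies
\begin{equation}\label{eq:pi}
\pi^2-(1+b)\pi+c=0.
\end{equation}
This gives two more singular points $P_2$ and $P_3$. By the genus formula, $P_1,P_2,P_3$ are nodes and there are no other singularities. The flexes in this chart are the roots of
\[
q(w)=3w^5+3w^4-bw^3+3cw+c.
\]
This polynomial is irreducible over $\C(b,c)$, being linear in $b$ with coprime coefficients. The preimages of $P_2$ and $P_3$ have degree at most $4$ over $\C(b,c)$, so they are not flexes.

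Let $k$ be generated over the function field of $\PGL_3$ by $b$, $c$, the roots of \eqref{eq:pi}, and one root $w_B$ of $q$. Let $k'$ be the splitting field of $q$ over $k$.

\begin{lem}\label{lem:quintic}
The group $\Gal(k'/k)$ has trivial center, and $\ed(k'/k)\geq2$.
\end{lem}

\begin{proof}
At $(b,c)=(-4/3,-4/81)$ we have
\[
81q=(9w^2+6w+2)^2(3w-1),\qquad \pi^2-(1+b)\pi+c=(\pi-\tfrac19)(\pi+\tfrac49).
\]
In the completed local ring at this point, $q$ is a product of one linear and two quadratic factors. The differentials of the discriminants $\delta_\pm$ of the quadratic factors are nonzero multiples of $-w^3\,db+(3w+1)\,dc$, evaluated at the double roots $w=(-1\pm i)/3$. They are independent, since $w^3/(3w+1)=(2\mp2i)/27$. So $\delta_+$ and $\delta_-$ are local coordinates.

The Galois group of $q$ over $\C(b,c)$ is thus transitive and contains a transposition, so it is $S_5$. Hence $\Gal(k'/k)$ is $A_4$ or $S_4$. Moreover, $k$ embeds in a monomial field with parameters $\delta_\pm$, with $w_B$ the root of the linear factor. The splitting field of $q$ over it contains $\sqrt{\delta_+}$ and $\sqrt{\delta_-}$. Proposition \ref{prop:val} with $p=2$ gives the bound.
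\end{proof}

\begin{prop}\label{prop:quartic}
We have $\ed(\Phi_4/K_4)\geq6$.
\end{prop}

\begin{proof}
Let $F$ be a monomial field over $k$ with parameters $\varepsilon,t_1,t_2,t_3$, where $v(\varepsilon)<0.01$ and $1<v(t_i)<1.01$. Let $f_0$ be the equation of \eqref{eq:quartic} over $k[[\varepsilon]]$. Its three nodes are $k[[\varepsilon]]$-points. Choose quartic forms $G_i$ over $k[[\varepsilon]]$ with $G_i(P_j)=\delta_{ij}$, and let $C$ be the curve $f_0+\sum t_iG_i=0$.

A general trinodal quartic is projectively equivalent to one of the form \eqref{eq:quartic}. To see this, place the preimages of one node at $0$ and $\infty$, take the two tangents there as $X$ and $Z$, rescale $w$, and reduce $Y$ modulo $X$ and $Z$. So by Lemma \ref{lem:generic}, the translate of $C$ by the generic element of $\PGL_3$ is a generic quartic.

By Lemma \ref{lem:node} (2), $C$ has an $F$-rational flex $A$ reducing to $P_1$. By Hensel's lemma, the simple flex $w_B$ lifts to an $F$-rational flex $B$. The reduction of the line $AB$ meets the reduction of $C$ twice at $P_1$, once at $w_B$ and once at $-1-w_B$. The two points of $C\cap AB$ other than $A$ and $B$ therefore have distinct $k$-rational reductions, so they are $F$-rational. Thus $K_4\subset F$.

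Let $L$ be the splitting field of the flexes of $C$. Apply Lemma \ref{lem:node} (1) to both branches at $P_1$ and to one branch at each of $P_2$ and $P_3$. We find that $3\Gamma_L$ contains $v(t_1)-v(\varepsilon)$, $v(t_1)$, $v(t_2)$ and $v(t_3)$. So $\Gamma_L/\Gamma_F$ contains $(\Z/3)^4$. The residue field of $L$ contains $k'$, since simple flexes lift. Proposition \ref{prop:val} and Lemma \ref{lem:quintic} give $\ed(L/F)\geq4+2$.
\end{proof}

\subsection{Adding a line}

We now pass from degree $d-1$ to degree $d$.

\begin{prop}\label{prop:step}
For $d\geq5$, we have $\ed(\Phi_d/K_d)\geq d+1+\ed(\Phi_{d-1}/K_{d-1})$.
\end{prop}

\begin{proof}
Let $k=K_{d-1}$, and let $C'\colon h=0$ be the generic curve of degree $d-1$ with its marked flexes $A$ and $B$. Choose affine coordinates over $k$ in which $AB$ is the line $y=0$ and meets $C'$ at $x=a_1,\dots,a_{d-1}$, with $A$ at $a_1$ and $B$ at $a_2$. Let $F$ be a monomial field over $k$ with parameters $\varepsilon_1,\varepsilon_2,t_1,\dots,t_{d-1}$ such that
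\[
v(\varepsilon_1)<v(\varepsilon_2)<0.01,\qquad 1<v(t_3)<v(t_j)<1.01\quad(j\neq3).
\]
Let $\Lambda$ be the line defined by $\ell=y-\varepsilon_1(x-a_2)-\varepsilon_2(x-a_1)$. It meets $C'$ in points $P_j$ whose $x$-coordinates $x_j\in k[[\varepsilon_1,\varepsilon_2]]$ reduce to $a_j$. Regard $h|_\Lambda$ as a polynomial in $x$, and put
\[
f=\ell h+G,\qquad G=h|_\Lambda\cdot\sum_{j=1}^{d-1}\frac{t_j}{x-x_j}.
\]
Then $G(P_j)$ is a unit times $t_j$. The curve $C\colon f=0$ is generic by Lemma \ref{lem:generic}.

\textit{The field $F$ contains $K_d$.} The function $\ell$ is a local parameter of $C'$ near the simple flexes $A$ and $B$, and its values at these points have valuations $v(\varepsilon_1)$ and $v(\varepsilon_2)$. So for $j=1,2$, the curvature of $C'$ at $P_j$ has valuation $v(\varepsilon_j)$, and the third derivative is a unit. Lemma \ref{lem:node} (2) gives $F$-rational flexes $A'$ and $B'$ of $C$, reducing to $A$ and $B$, with
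\[
v(\ell(A'))=v(\varepsilon_1),\qquad v(\ell(B'))=v(\varepsilon_2).
\]
On the line $A'B'$, the form $\ell/\varepsilon_1$ therefore reduces to a nonzero linear form vanishing at $B$. The restriction of $f/\varepsilon_1$ to this line reduces to the product of that form and $h|_{AB}$. This product has $k$-rational zeros, all simple except for a double zero at $B$. One of the two zeros above $B$ is $B'$, so all points of $C\cap A'B'$ are $F$-rational.

\textit{The ramification.} Let $L$ be the splitting field of the flexes of $C$. By Lemma \ref{lem:marked}, the curvature of $C'$ at $P_3$ is a unit. Lemma \ref{lem:node} (1), applied to $C'$ at $P_1,P_2,P_3$, shows that $3\Gamma_L$ contains
\[
v(t_1)-v(\varepsilon_1),\qquad v(t_2)-v(\varepsilon_2),\qquad v(t_3).
\]
For the branch $\Lambda$ at $P_j$, the main term of \eqref{eq:branch} is $-2\sum_it_i(x-x_i)^{-3}$. Let $j\neq3$ and consider the circle $3v(x-x_j)=v(t_j)-v(t_3)$. The terms of degree $-3$ and $0$ in $x-x_j$ have valuation $v(t_3)$ there, and all other terms, including the error $E''$, have larger valuation. So $3\Gamma_L$ also contains $v(t_j)-v(t_3)$. These elements generate $\Gamma_F$, so $\Gamma_L/\Gamma_F$ contains $(\Z/3)^{d+1}$.

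\textit{The residue extension.} The flexes of $C'$ other than $A$ and $B$ are simple flexes at smooth points of the reduction $yh=0$, so they lift to flexes of $C$. Thus the residue field of $L$ splits $\Phi_{d-1}$. We conclude by Lemma \ref{lem:marked} and Proposition \ref{prop:val}.
\end{proof}

\begin{cor}\label{cor:flex}
For $d\geq4$, we have $\ed(\Phi_d/K_d^0)\geq\ed(\Phi_d/K_d)\geq d(d+3)/2-8$.
\end{cor}

\begin{proof}
The right-hand side is $6$ for $d=4$, and it increases by $d+1$ from $d-1$ to $d$.
\end{proof}

\section{Weierstrass points}\label{sec:W}

In this section, we prove the lower bound for Weierstrass points in genus $g\geq4$.

\subsection{Slopes of differentials}

Let $Y$ be a stable pointed curve over $k$ with smooth geometrically irreducible components and rational nodes. Suppose that the components, with their special points, give a generic point of the product of their moduli spaces. By \cite{DM69}, $Y$ has a deformation over $k[[t_e]]$, with one variable for each node $e$, in which that node has equation $xx'=t_e$. Its fiber $X$ over a monomial field $F$ with parameters $t_e$ is a generic pointed curve. We call $X$ a \textit{smoothing} of $Y$.

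Give the edge $e$ of the dual graph the length $v(t_e)$. The points of $X$ reducing to the node $e$ form an annulus $0<v(x)<v(t_e)$, which maps to the edge by $\rho=v(x)$. We call $\rho$ \textit{irrational} if $\rho\notin\Q\Gamma_F$.

Let $\omega\neq0$ be a differential on $X$ with poles only at the marked points. Write $\omega=\sum c_nx^n\,dx/x$ on the annulus, and put $f_\omega(\rho)=\min_n(v(c_n)+n\rho)$. These functions are concave on the edges and glue to a continuous function on the graph. At each vertex, a scalar multiple of $\omega$ has a nonzero reduction $\bar\omega$ on the corresponding component, and
\begin{equation}\label{eq:slope}
\text{the outgoing slope of $f_\omega$ along $e$ is }\operatorname{ord}_e(\bar\omega)+1.
\end{equation}
Away from the nodes, the poles of $\bar\omega$ are bounded by those of $\omega$ (cf.\ \cite{AB15}).

Let $\mathcal V$ be a $g$-dimensional $F$-vector space of such differentials. Its ramification points on the annulus are the zeros of the Wronskian. Let $S(\rho)$ be the set of slopes at $\rho$ of the functions $f_\omega$ for $0\neq\omega\in\mathcal V$.

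\begin{lem}\label{lem:slopes}
For irrational $\rho$, the set $S(\rho)$ has $g$ elements, and the dominant term of the Wronskian at $\rho$ has degree $\sum_{s\in S(\rho)}s$. The reductions $\bar\omega$ on each component include $g$ linearly independent ones.
\end{lem}

\begin{proof}
Choose $\omega_1\neq0$, with dominant term of degree $n_1$. Choose $\omega_2\neq0$ in the hyperplane $c_{n_1}=0$, with dominant term of degree $n_2$, and continue. This gives a basis with distinct slopes $n_j$. The values $f_{\omega_j}(\rho)$ are distinct modulo $\Gamma_F$, so no other slope occurs. The dominant term of the Wronskian with respect to $x\,d/dx$ is the product of the dominant terms of the $\omega_j$ and the Vandermonde determinant of the $n_j$. The same elimination at an end of the annulus gives a basis whose reductions have distinct orders at the node.
\end{proof}

\subsection{A cycle of curves}

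Let $n=g-2$. Let $(Y_i,P_i,Q_i)$, for $1\leq i\leq n$, be jointly generic two-pointed curves over a field $k$, where $Y_1$ has genus $2$ and the others have genus $1$. Glue $Q_i$ to $P_{i+1}$ to form a node $e_i$ for $1\leq i<n$, and glue $Q_n$ to $P_1$ to form a node $e_0$. Let $X/F$ be a smoothing with edge lengths $\ell_0,\dots,\ell_{n-1}$, where $\ell_0$ is sufficiently large compared with the others. Let $L$ be the splitting field of its Weierstrass points.

Let $m_i$ be the sum of the genera of $Y_1,\dots,Y_i$. Thus $m_0=0$ and $m_i=i+1$ for $i\geq1$.

\begin{prop}\label{prop:cycle}
\leavevmode
\begin{enumerate}
\item For each $0\leq i<n$, $L$ contains a $g$-th root of an element of $F$ of valuation $\ell_i$.
\item The ramification points of $|K_{Y_1}+P_1+(g-2)Q_1|$ on $Y_1$, and those of $|(i+1)P_i+(g-1-i)Q_i|$ on $Y_i$ for $2\leq i\leq n$, are defined over the residue field of $L$.
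\end{enumerate}
\end{prop}

\begin{proof}
Orient the cycle by increasing $i$, and take $\mathcal V=H^0(X,K_X)$. Suppose that $f_\omega$ enters $Y_i$ with slope $\sigma$ and leaves it with slope $\sigma'$. By \eqref{eq:slope}, the divisor $K_{Y_i}+(1+\sigma)P_i+(1-\sigma')Q_i$ has a section. Let $h$ be the genus of $Y_i$. Vanishing at a generic point imposes independent conditions, so Riemann--Roch gives $\sigma'\leq\sigma+h$ if $\sigma\geq0$ or $\sigma'\leq0$, and $\sigma'\leq\sigma+h+1$ otherwise. Hence $\sigma'\leq T_i(\sigma)$, where
\[
T_i(\sigma)=\begin{cases}\sigma+h+1&(-h\leq\sigma<0),\\ \sigma+h&(\text{otherwise}).\end{cases}
\]
The function $T_i$ is strictly increasing, except that $T_i(-1)=T_i(0)$. For $j\in\Z$, put
\[
\lambda_j(m)=\begin{cases}m-j&(m>j),\\ m-j-1&(m\leq j).\end{cases}
\]
Then $\lambda_j$ never vanishes, and $T_i(\lambda_j(m_{i-1}))=\lambda_j(m_i)$. Therefore
\begin{equation}\label{eq:propagate}
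\sigma\leq\lambda_j(m_{i-1})\Rightarrow\sigma'\leq\lambda_j(m_i),\qquad
\sigma'\geq\lambda_j(m_i)\Rightarrow\sigma\geq\lambda_j(m_{i-1}).
\end{equation}

We combine \eqref{eq:propagate} with concavity on the edges and the fact that the slope has integral zero around the cycle. If the slope were at least $g$ somewhere on $e_0$, the case $j=-1$ would make it positive everywhere. The case $j=g-1$ likewise excludes slopes at most $-g$ on $e_0$. For $0\leq j\leq g-2$, define $\rho_j$ by
\[
g\rho_j=-\sum_{i=0}^{n-1}\lambda_j(m_i)\ell_i.
\]
The coefficient of $\ell_0$ is $j+1$, so $0<\rho_0<\dots<\rho_{g-2}<\ell_0$. Suppose that the slope at a point $\rho$ of $e_0$ is at least $g-1-j=\lambda_j(m_n)$. Going backward around the cycle, it is at least $\lambda_j(m_i)$ on each $e_i$, including $e_0$. Integration gives
\[
0\geq g\rho+\sum_{i=0}^{n-1}\lambda_j(m_i)\ell_i,
\]
that is, $\rho\leq\rho_j$. If instead the slope at $\rho$ is at most $-j-1=\lambda_j(m_0)$, then going forward gives $\rho\geq\rho_j$. Put $\rho_{-1}=0$ and $\rho_{g-1}=\ell_0$. By Lemma \ref{lem:slopes}, for irrational $\rho$ we obtain
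\begin{equation}\label{eq:window}
S(\rho)=\{-j,\dots,g-1-j\}\qquad(\rho_{j-1}<\rho<\rho_j,\ 0\leq j\leq g-1).
\end{equation}

So the Newton polygon of the Wronskian has a side of length $g$ at each $\rho_j$ with $0\leq j\leq g-2$. One of the coefficients $\lambda_j(m_i)$, $0\leq i<n$, is $\pm1$. Hence $\rho_j$ has order $g$ modulo $\Gamma_F$, and no intermediate term lies on this side. The corresponding Weierstrass points satisfy $x^g=c_j(1+\eta)$ with $c_j\in F$, $v(c_j)=g\rho_j$ and $v(\eta)>0$. By Hensel's lemma, $c_j$ is a $g$-th power in $L$. Writing $\Sigma=\sum_i\ell_i$, we have
\[
g\rho_1-g\rho_0=\Sigma,\qquad g\rho_j-g\rho_{j-1}=\Sigma+\ell_{j-1}\quad(2\leq j\leq g-2).
\]
So the $v(c_j)$ generate $\Gamma_F$, which proves (1).

By \eqref{eq:window}, slopes are at most $0$ at the end of $e_0$ and at least $0$ at its beginning. Using $\sigma'\leq T_i(\sigma)$, we get $\sigma\leq m_{i-1}$ and $\sigma'\geq m_i-(g-1)$ at $Y_i$. Thus every reduction $\bar\omega$ on $Y_i$ is a section of
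\[
K_{Y_i}+(1+m_{i-1})P_i+(g-m_i)Q_i.
\]
This divisor has $h^0=g$. By Lemma \ref{lem:slopes}, the Wronskian of $X$ reduces on $Y_i-\{P_i,Q_i\}$ to the Wronskian of this complete linear series. So each of its ramification points there is the reduction of a Weierstrass point, which proves (2).
\end{proof}

\subsection{The curve of genus two}

Fix a prime $p$ dividing $g/\gcd(g,2)$.

\begin{prop}\label{prop:genus2}
Over any field $k$, there are a monomial field $F$ with five parameters and a generic two-pointed curve $(X,P,Q)$ of genus two over $F$ with the following property. The splitting field $L$ of the ramification points of $|K_X+P+(g-2)Q|$ satisfies $\Gamma_L\supset p^{-1}\Gamma_F$.
\end{prop}

\begin{proof}
Consider the graph with two vertices $A,B$ joined by three paths $E_1,E_2,E_3$ of lengths $a,b,c$. Add a vertex carrying $P$ on $E_1$ at distance $U$ from $B$, and a vertex carrying $Q$ on $E_2$ at distance $V/(g-2)$ from $B$. This is the dual graph of a stable two-pointed curve with four rigid rational components. Let $X$ be a smoothing with $(a,b,c,U,V)$ very close to $(3,5,4,1,2)$.

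Let $D=A+B+P+(g-2)Q$, a divisor of degree $g+1$ on the graph. For a continuous piecewise linear function $f$ with integer slopes, let $D_f(y)$ be $D(y)$ minus the sum of the outgoing slopes at $y$. Let $R$ be the set of $f$ with $D_f\geq0$. It is closed under adding constants and taking minima, and its members have bounded slopes. By \eqref{eq:slope}, it contains $f_\omega$ for every nonzero $\omega\in H^0(K_X+P+(g-2)Q)$. Call a point $y$ other than a vertex \textit{critical} if $D_f(y)\geq g$ for some $f\in R$.

If $s_i$ is the slope of $f$ at $A$ along $E_i$, put
\[
Z_1=s_1a+U,\qquad Z_2=s_2b+V,\qquad Z_3=s_3c.
\]
Integration along $E_i$ gives
\begin{equation}\label{eq:paths}
f(B)-f(A)=Z_i-\sum_{y}D_f(y)\operatorname{dist}(y,B),
\end{equation}
where $y$ runs over the interior of $E_i$ and distance is measured along $E_i$. The $Z_i$ are pairwise distinct, since $a,b,c,U,V$ are linearly independent over $\Q$. So $D_f$ meets the interiors of at least two paths. If $D_f(y)\geq g$, it follows that $D_f=gy+y'$ with $y'$ on another path, and \eqref{eq:paths} expresses $g\operatorname{dist}(y,B)$ as some $Z_i-Z_j$. Hence there are finitely many critical points.

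We claim that every critical point $y$ is the image of a ramification point. This is a special case of the results of \cite{AGR23}, and we give the short proof. At a noncritical irrational point $\rho$, two members of $R$ that are linear near $\rho$ have slopes differing by less than $g$. Otherwise we could make them agree at $\rho$ and take their minimum. By Lemma \ref{lem:slopes}, $S(\rho)$ then consists of $g$ consecutive integers and contains all such slopes. The slope of some $f\in R$ drops by $g$ at $y$, so the sets $S(\rho)$ just before and just after $y$ are different intervals. They have different sums, and the Wronskian has a zero over $y$.

Each row of the following table defines $f\in R$ with $D_f=gy+y'$. Indeed, $s_1+s_2+s_3=1$, the distances are positive and less than the lengths of the paths (the last row uses $g\geq4$), and the three values in \eqref{eq:paths} agree.
\[
\begin{array}{c|c|c|c|c}
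(s_1,s_2,s_3)&\text{path of }y&g\operatorname{dist}(y,B)&\text{path of }y'&\operatorname{dist}(y',B)\\ \hline
(0,0,1)&E_2&V-U&E_3&c-U\\
(0,0,1)&E_3&c-U&E_2&V-U\\
(1,0,0)&E_1&a+U&E_2&V\\
(0,1,0)&E_2&b+V&E_1&U\\
(-1,-1,3)&E_3&3c+b-V&E_1&U-a+b-V
\end{array}
\]
The entries of the middle column therefore lie in $g\Gamma_L$. They generate the group with basis $a,b,c,U,V$, because
\[
(3c+b-V)-3(c-U)-(b+V)+2(V-U)=U.
\]
The group $\Gamma_F$ has basis $a,b,c,U,V/(g-2)$, and $V/g$ has order $g/\gcd(g,2)$ modulo $\Gamma_F$. Hence $\Gamma_L\supset p^{-1}\Gamma_F$.
\end{proof}

\subsection{The elliptic curves}

Let $k_1$ be the function field of $\cM_{1,2}^{\,n-1}$, with generic curves $(Y_i,P_i,Q_i)$ for $2\leq i\leq n$. Take $Q_i$ as the origin of $Y_i$. The ramification points in Proposition \ref{prop:cycle} (2) are the solutions of $gx=(i+1)P_i$.

\begin{lem}\label{lem:elliptic}
The splitting field of all these solutions contains a Galois extension $k_1'/k_1$ whose group has trivial center and which satisfies $\ed(k_1'/k_1)\geq2(n-1)$.
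\end{lem}

\begin{proof}
Write $(i+1)/g=\alpha/\beta$ in lowest terms. Since $i+1<g$, there is a prime $q_i$ dividing $\beta$. If $\beta z=P_i$, then $\alpha z$ is a solution, and $z$ is an integral combination of $\alpha z$ and $P_i$. So the splitting field contains the field $k_1'$ of all points $z\in Y_i$ with $q_iz=P_i$, for all $i$. Its Galois group is $\prod_i\F_{q_i}^2\rtimes\SL_2(\F_{q_i})$, and each factor has trivial center.

Degenerate $(Y_i,P_i)$ to the Tate curve of period $ss'$ with the point $s$, over a monomial field with parameters $s,s'$. This is a smoothing of a cycle of two rational curves, so it is generic. The division points give $q_i$-th roots of $s$ and $ss'$. By Proposition \ref{prop:val}, removing the $i$-th factor lowers the essential dimension by at least $2$. The bound follows by induction.
\end{proof}

\begin{cor}\label{cor:W}
For $g\geq4$, the Weierstrass points of the generic curve over $\C(\cM_g)$ have essential dimension at least $3g-3$.
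\end{cor}

\begin{proof}
Apply Proposition \ref{prop:genus2} over $k_1$ to obtain a field $k_2$ and a curve $(Y_1,P_1,Q_1)$. Then apply Proposition \ref{prop:cycle} over $k_2$ to obtain $L/F$. Compose the valuation of $F$ with that of its residue field $k_2$. The resulting valuation has residue field $k_1$, and its value group $\Gamma$ is an extension of $\Z^n$ by $\Z^5$. By Propositions \ref{prop:cycle} and \ref{prop:genus2}, its extension to $L$ has value group containing $p^{-1}\Gamma$ and residue field containing $k_1'$. Proposition \ref{prop:val} and Lemma \ref{lem:elliptic} give
\[
\ed(L/F)\geq(n+5)+2(n-1)=3g-3.\qedhere
\]
\end{proof}

\section{Lines on the quintic threefold}\label{sec:quintic}

In this section, we prove the lower bound $101$. One parameter is detected by a double line, and the other $100$ by fifth roots that appear near the Fermat quintic.

\subsection{Special lines on the Fermat quintic}

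Put $\Phi=x_0^5+\dots+x_4^5$ and $\Pi=x_0x_1x_2x_3x_4$. Let $V$ be the span of the $100$ quintic monomials other than $\Pi$ whose exponents are at most $3$. The space $\C\Pi\oplus V$ is complementary to the tangent space at $\Phi$ of its $\GL_5$-orbit.

A \textit{special line} is a line $\ell\subset\{\Phi=0\}$ of the form
\[
x_i=s,\quad x_{i'}=\zeta s,\quad x_j=t,\quad x_{j'}=\xi t\qquad(\zeta^5=\xi^5=-1),
\]
where the four indices are distinct and the remaining coordinate is zero. For $G\in V$, let $a_\ell(G)$ and $b_\ell(G)$ be the coefficients of $s^3t^2$ and $s^2t^3$ in $G|_\ell$.

\begin{lem}\label{lem:independent}
Among the quadratic forms $a_\ell b_\ell$ on $V$, there are $100$ algebraically independent ones.
\end{lem}

\begin{proof}
We begin on $\PP^1\times\PP^1$. Let $P$ and $Q$ be sections of $\cO(5,0)$ and $\cO(0,5)$ with simple zeros, and let $\Xi$ be the set of $25$ points $P=Q=0$. The sections of $\cO(5,5)$ vanishing on $\Xi$ form the $11$-dimensional space
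\[
W=P\cdot H^0(\cO(0,5))+Q\cdot H^0(\cO(5,0)).
\]
We claim that for general $(a,b)\in H^0(\cO(3,2))\oplus H^0(\cO(2,3))$, the pairs $(a',b')$ in the same space with $ab'+ba'\in W$ are the multiples of $(a,-b)$.

It is enough to find one such $(a,b)$. Let $R$ be a smooth curve of class $(3,1)$ that misses $\Xi$. If $Pq+Qp\in W$ vanishes on $R$, then $p/P=-q/Q$ on $R$. The two sides have no common pole, so they are constant, and $Pq+Qp=0$. Hence no nonzero element of $W$ vanishes at $11$ general points of $R$. The restriction of $H^0(\cO(2,3))$ to $R\cong\PP^1$ is injective, so it is the complete linear series of degree $11$. Choose $b$ cutting out $11$ general points on $R$, and let $a$ define the union of $R$ and a general curve of class $(0,1)$. If $ab'+ba'\in W$, then it vanishes at these points and so is zero. As $a$ and $b$ are coprime, the claim follows.

Now let $G\in V$ be general, and let $H\in V$ be killed by the differentials at $G$ of all $a_\ell b_\ell$. For disjoint pairs of indices $S$ and $T$, let $G_{ST}$ be the part of $G$ of degree $3$ in the variables of $S$ and degree $2$ in those of $T$. The special lines attached to $S$ and $T$ correspond to a set $\Xi$ as above, on which $G_{ST}H_{TS}+G_{TS}H_{ST}$ vanishes. By the claim,
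\[
H_{ST}=\lambda_{ST}G_{ST},\qquad\lambda_{TS}=-\lambda_{ST}.
\]
If $S$ meets $S'$ and $T$ meets $T'$, the two parts share a monomial $x_i^3x_j^2$, so $\lambda_{ST}=\lambda_{S'T'}$. Thus $\lambda_{01,23}=\lambda_{03,12}=\lambda_{23,01}=-\lambda_{01,23}$, and by symmetry all $\lambda_{ST}$ vanish. Every monomial of $V$ occurs in some part, so $H=0$.
\end{proof}

Given a basis $z_1,\dots,z_{100}$ of $V^*$ and $0\neq a\in V^*$, let $\nu(a)\in\Z^{100}$ be the $i$-th unit vector, where $i$ is the least index such that $z_i$ occurs in $a$. The next argument is of the kind used by Bieri--Groves \cite{BG84}.

\begin{lem}\label{lem:flag}
There is a basis of $V^*$ such that the vectors $\nu(a_\ell)+\nu(b_\ell)$ span $\F_5^{100}$, and $z_{100}$ is one of the forms $a_\ell$ or $b_\ell$.
\end{lem}

\begin{proof}
Give $100$ algebraically independent forms $a_\ell b_\ell$ valuations that are linearly independent over $\Q$, and extend to a real valuation $w$ of $\C(V)$. Choose a basis of $V^*$ adapted to the filtration by $w$, with $w(z_1)\leq\dots\leq w(z_{100})$. The values of $w$ on $V^*$ span a $\Q$-vector space of dimension $100$, so the $w(z_i)$ are linearly independent. It follows that the vectors $\nu(a_\ell)+\nu(b_\ell)$ span $\Q^{100}$. In particular the last unit vector is some $\nu(a_\ell)$ or $\nu(b_\ell)$, which gives the second assertion after scaling.

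Regard these vectors as the edges of a graph on $100$ vertices, with loops allowed. Over a field of characteristic different from $2$, they span if and only if no connected component is bipartite. So they span $\F_5^{100}$ as well.
\end{proof}

\subsection{A quintic with a double line}

Fix such a basis. After permuting the coordinates and multiplying them by fifth roots of unity, we may assume that $z_{100}(G)$ is the coefficient of $s^3t^2$ in $G(s,-s,t,-t,0)$. Let $k$ be a monomial field over the function field of $\GL_5$, with parameters $\varepsilon_2,\dots,\varepsilon_{100}$ such that
\[
v(\varepsilon_2)<\dots<v(\varepsilon_{100}),\qquad v(\varepsilon_{100})>2v(\varepsilon_{99}).
\]
Define $G\in V\otimes k$ by $z_1(G)=1$ and $z_i(G)=\varepsilon_i$ for $i\geq2$. Let $F=k((\tau))$, valued by the composite of the $\tau$-adic valuation and the valuation of $k$. The valuations of the $z_i(\tau G)$ form an increasing basis of $\Gamma_F$. For $\lambda\in k[[\tau]]$, put
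\[
f_\lambda=\Phi+\tau(\lambda\Pi+G).
\]

\begin{lem}\label{lem:double}
For some $\lambda\in k[[\tau]]$, the scheme of lines on $f_\lambda=0$ has an isolated point of length $2$.
\end{lem}

\begin{proof}
For $p=(p_2,p_3,p_4)$, let $a(p)$ and $b(p)$ be the coefficients of $s^3t^2$ and $s^2t^3$ in $G(s,-s,tp)$. Then $a=0$ is a generic conic. Expand $a=\alpha_0+\alpha_1p_4+\cdots$ on the curve $1+p_3^5+p_4^5=0$ at the point $p=(1,-1,0)$. We have $\alpha_0=\varepsilon_{100}$. The coefficient $\alpha_1$ is the value at $G$ of a linear form independent of $z_{100}$, so $v(\alpha_1)\leq v(\varepsilon_{99})$. By Hensel's lemma, $a$ has a $k$-rational zero $p^0$ on this curve. As the conic is generic, the zero is simple and has nonzero coordinates.

Now work $\tau$-adically, and consider the lines
\[
(s,\ -s+\beta_1s+\beta_2t,\ t,\ p_3t+q_3s,\ p_4t+q_4s)
\]
near $\beta=q=0$, $p=p^0$. Let $E_i$ be the coefficient of $s^{5-i}t^i$ in the restriction of $f_\lambda$. By the implicit function theorem, $E_0=E_1=E_4=E_5=0$ determines $\beta_1,\beta_2,q_3,p_3$ as power series in $y=p_4-p_4^0$, $z=q_4$ and $\tau$. Modulo $\tau$, we have $\beta_1=O(z^5)$, $\beta_2=O(z^4)$ and $q_3=-(p_4/p_3)^4z+O(z^2)$. The two remaining equations become
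\begin{align*}
E_2&=z^3u'+\tau\bigl(a(p(y))+O(z,\tau)\bigr),\\
E_3&=z^2u+\tau\bigl(b(p(y))-\lambda p_3(y)p_4(y)+O(z,\tau)\bigr).
\end{align*}
Here $p(y)$ parametrizes the plane Fermat curve, $u,u'\in k[[y,z]]$, and $O(z,\tau)$ denotes an element of the ideal $(z,\tau)$. The constant term of $u$ is the value of $-10p_4^3/p_3^5$ at $p^0$, so $u$ is a unit.

Replace $E_2$ by $\tau^{-1}(E_2-zu'u^{-1}E_3)=a(p(y))+O(z,\tau)$. Since $p^0$ is a simple zero of $a$, this equation determines $y\in(z,\tau)$. Then $E_3$ becomes a series $E(z,\tau,\lambda)$ with $\partial_z^2E$ a unit. Its critical point is $z=O(\tau)$, and its critical value is
\[
\tau\bigl(b(p^0)-\lambda p_3^0p_4^0+O(\tau)\bigr).
\]
Hensel's lemma gives $\lambda\in k[[\tau]]$ for which this vanishes, and then $E$ has a zero of order exactly $2$.
\end{proof}

\begin{lem}\label{lem:fifth}
For every $\lambda\in k[[\tau]]$, the splitting field $L$ of the reduced isolated lines on $f_\lambda=0$ satisfies $\Gamma_L\supset5^{-1}\Gamma_F$.
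\end{lem}

\begin{proof}
Take a special line, say $\ell=(s,\zeta s,t,\xi t,0)$, and consider the lines
\[
\bigl(s,\ \zeta s+\tau(\beta_1s+\beta_2t),\ t,\ \xi t+\tau(\beta_3s+\beta_4t),\ \tau^{1/5}(Xs+Yt)\bigr).
\]
Restrict $f_\lambda$, divide by $\tau$, and reduce modulo $\tau^{1/5}$. The coefficients of $s^5$, $s^4t$, $st^4$ and $t^5$ determine the $\beta_i$ in terms of $X$ and $Y$. The other two equations are
\[
10X^3Y^2+a_\ell(G)=0,\qquad10X^2Y^3+b_\ell(G)=0.
\]
Their solutions are simple and satisfy $100(XY)^5=a_\ell(G)b_\ell(G)$. So they lift to reduced isolated lines. The product $\tau^{2/5}XY$ of two coordinates of such a line lies in $L$, and five times its valuation is the valuation of $a_\ell(\tau G)b_\ell(\tau G)$. In our basis of $\Gamma_F$ this is $\nu(a_\ell)+\nu(b_\ell)$. We conclude by Lemma \ref{lem:flag}.
\end{proof}

\subsection{The branch divisor}

Let $\mathcal I\to\PP^{125}$ be the variety of pairs consisting of a quintic and a line on it. It is smooth and irreducible, and every finite fiber has length $2875$, the degree of the relevant top Chern class (see \cite{Har79}).

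\begin{lem}\label{lem:branch}
The quintics with a line at which $\mathcal I\to\PP^{125}$ is not \'etale form an irreducible hypersurface $\Delta$. For $\lambda$ as in Lemma \ref{lem:double}, the translate of $f_\lambda$ by the generic element of $\GL_5$ is a generic point of $\Delta$. The fiber over $\C(\Delta)$ consists of one line of length $2$ and $2873$ reduced lines, which the Galois group permutes transitively.
\end{lem}

\begin{proof}
The non-\'etale locus is a divisor in $\mathcal I$. Let $\ell=\{x_2=x_3=x_4=0\}$, and write a quintic containing $\ell$ as $\sum_{j\geq2}x_jf_j(x_0,x_1)$ modulo the square of the ideal $I_\ell$. It is non-\'etale at $\ell$ if and only if $\sum l_jf_j=0$ for a nonzero triple $l=(l_2,l_3,l_4)$ of linear forms. Up to scalars, the triples of rank $2$ form a $5$-dimensional family, and each imposes $6$ conditions. Those of rank $1$ form a $3$-dimensional family, and each imposes $5$ conditions. So the divisor is irreducible and is dominated by the triples of rank $2$.

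The map $\GL_5\times(\Phi+\C\Pi+V)\to\C^{126}$ is \'etale along $\GL_5\times\{\Phi\}$. The $100$ coordinates of $\tau G$ and the $25$ coordinates of $\GL_5$ are algebraically independent in $F$. So the translate of $f_\lambda$ is a point of $\PP^{125}$ of transcendence degree at least $124$. It lies on $\Delta$, which is therefore a hypersurface having it as a generic point.

Fix $\ell$ and $l$ of rank $2$. The corresponding linear system $W$ contains all quintics in $I_\ell^2$. A line disjoint from $\ell$ therefore imposes $6$ independent conditions on $W$. So the pairs consisting of a member of $W$ and such a line on it form a smooth irreducible variety of dimension $\dim W$. On the generic member of $W$, these lines are thus finite in number, reduced, and conjugate.

The lines $\ell'\neq\ell$ meeting $\ell$ form a $4$-dimensional family, and each imposes $4$ conditions on the quintics in $I_\ell^2$. Let $y=\ell\cap\ell'$. As the quintic varies in $W$, the vector $(f_j(y))$ ranges over the annihilator of $l(y)$. So $\ell'$ imposes a fifth condition unless its normal direction is $l(y)$, and this happens only in a $2$-dimensional family. Hence the generic member of $W$ contains no such line. So $\ell$ is its only non-\'etale line, and it has length $2$ by Lemma \ref{lem:double}.
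\end{proof}

\begin{cor}\label{cor:lines}
The lines on the generic quintic threefold have essential dimension at least $101$.
\end{cor}

\begin{proof}
Let $k'/\C(\Delta)$ be the splitting field of the $2873$ reduced lines, with Galois group $H$, and put $k''=k'^{Z(H)}$. The cover has a point of ramification index $2$ over $\Delta$. By Proposition \ref{prop:val}, its essential dimension is at least $1+\ed(k''/\C(\Delta))$.

The center of a transitive permutation group acts freely. So $|Z(H)|$ divides $2873$, and in particular is prime to $5$. Embed $\C(\Delta)$ in $F$ as in Lemma \ref{lem:branch}. The value group of $k'F$ contains $5^{-1}\Gamma_F$ by Lemma \ref{lem:fifth}. Since $[k'F:k''F]$ is prime to $5$, so does the value group of $k''F$. Proposition \ref{prop:val} now gives $\ed(k''/\C(\Delta))\geq100$.
\end{proof}

\section{Summary of the bounds}\label{sec:summary}

In this section, we combine the lower bounds with the count of moduli.

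\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For $d\geq4$, the flexes of the generic plane curve of degree $d$ have essential dimension $d(d+3)/2-8$ over $K_d^0$.
\item For $g\geq3$, the Weierstrass points of the generic curve of genus $g$ have essential dimension $3g-3$ over $\C(\cM_g)$.
\item The lines on the generic quintic threefold have essential dimension $101$ over $\C(\PP^{125})$.
\end{enumerate}
\end{thm}

\begin{proof}
A general plane curve of degree at least $4$ and a general quintic threefold have no nontrivial projective automorphisms. The covers in (1) and (3) are equivariant under $\PGL_3$ and $\PGL_5$, so they descend to the fields of invariants. These have transcendence degrees $d(d+3)/2-8$ and $125-24=101$. In (2), the upper bound is $\dim\cM_g$.

The lower bounds in (1) and (3) are Corollaries \ref{cor:flex} and \ref{cor:lines}, and the lower bound in (2) for $g\geq4$ is Corollary \ref{cor:W}. For $g=3$, the Weierstrass points are the flexes of the canonical quartic and $\C(\cM_3)\subset K_4^0$, so the bound follows from (1).
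\end{proof}

\end{document}
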